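\documentclass[leqno,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\PU}{\mathbf{P}\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\bar\partial}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sEnd}{\mathscr{E}\mathrm{nd}}
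\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ua}{\underline{a}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Lie}{\mathrm{Lie}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spec}{spec}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Singular $G_2$--instantons over twisted connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
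We extend the gluing theorem of Sá Earp and Walpuski from holomorphic vector bundles to reflexive sheaves with non-degenerate point singularities. The resulting $G_2$--instantons have non-removable singularities along a union of circles, whose position is one of the unknowns of the problem. We verify the hypotheses in an example. This appears to give the first $G_2$--instanton with one-dimensional singular set over a compact manifold with holonomy $G_2$.
\end{abstract}

\section{Introduction}

A \textbf{$G_2$--manifold} is a $7$--manifold $Y$ equipped with a torsion-free $G_2$--structure $\phi\in\Omega^3(Y)$. A \textbf{$G_2$--instanton} over $Y$ is a connection $A$ with $F_A\wedge\psi=0$, where $\psi:=*\phi$. Donaldson and Thomas \cite{DT} proposed to count these connections. One of the difficulties is that their limits may have non-removable singularities \cite{Tian}. The basic model of such a singularity is the product of a line with a conical Hermitian--Yang--Mills (HYM) connection over $\C^3\setminus\{0\}$. In this article we construct $G_2$--instantons with singularities of this kind over compact manifolds with holonomy $G_2$.

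The manifolds are the \textbf{twisted connected sums} of \cite{Kov,CHNP}. A \textbf{building block} $(Z,\Sigma)$ is a simply-connected smooth projective $3$--fold fibred over $\PP^1$, with a smooth anticanonical $K3$ fibre $\Sigma$, subject to some topological conditions. Two building blocks \textbf{match} if $\Sigma_\pm$ carry hyperkähler structures $(\omega_{I,\pm},\omega_{J,\pm},\omega_{K,\pm})$, with $[\omega_{I,\pm}]$ the restriction of a Kähler class on $Z_\pm$ and $\omega_{J,\pm}+i\omega_{K,\pm}$ holomorphic, and there is a diffeomorphism $\fr\colon\Sigma_+\to\Sigma_-$ with
\[
  \fr^*(\omega_{I,-},\omega_{J,-},\omega_{K,-})=(\omega_{J,+},\omega_{I,+},-\omega_{K,+}).
\]
In that case $V_\pm:=Z_\pm\setminus\Sigma_\pm$ are asymptotically cylindrical (ACyl) Calabi--Yau $3$--folds. The products $Y_\pm:=S^1\times V_\pm$ can be joined along a neck of length about $2T$ to a compact $G_2$--manifold $(Y,\phi_T)$ with holonomy $G_2$, for every $T\gg1$.

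Building on \cite{SE}, Sá Earp and Walpuski \cite[Theorem 1.2]{SW} constructed $G_2$--instantons over $(Y,\phi_T)$ from suitable pairs of holomorphic vector bundles over $Z_\pm$. Examples were found in \cite{Wal,MNS}. Jacob and Walpuski \cite{JW} produced HYM connections on reflexive sheaves over $V_\pm$, as a first step towards a singular version of this construction. The behaviour of such connections at singular points is described in \cite{JSW,CS}. The gluing, however, meets a new difficulty: the linearised equation has infinitely many obstructions, supported at the circles $S^1\times\{p\}$, where $p$ is a singular point. Wang \cite{Wang1} showed that, for singularities modelled on stable bundles over $\PP^2$, deforming the circles can remove these obstructions only if the bundle is a twist of $T\PP^2$. We carry out the gluing in this remaining case.

\begin{definition}
\label{def:nondeg}
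A reflexive sheaf on a complex $3$--fold has a \textbf{non-degenerate singularity} at $p$ if, in holomorphic coordinates $z$ centred at $p$, it is isomorphic to
\[
  \sE_0:=\ker\big(\sO^{3}\to\sO,\ e\mapsto z\cdot e:=z_1e_1+z_2e_2+z_3e_3\big).
\]
\end{definition}

This does not depend on the coordinates, since any two triples generating the maximal ideal differ by an invertible matrix. Away from the origin, $\sE_0$ is the pullback of $T\PP^2(-2)$. The Euclidean metric on $\sO^3$ induces a metric $H_0$ on $\sE_0$ and hence a $\PU(2)$--connection $A_0$, the pullback of the Fubini--Study connection. It is HYM. We also regard $A_0$ as a $G_2$--instanton over $\R^7=\R\times\C^3$, singular along $\R\times\{0\}$.

\begin{theorem}
\label{thm:main}
Let $(Z_\pm,\Sigma_\pm)$ be matching building blocks with twisted connected sum $(Y,\phi_T)$. Let $\sE_\pm$ be reflexive sheaves of rank $n\geq2$ over $Z_\pm$ such that:
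\begin{itemize}
\item[\rm(H1)] All singularities of $\sE_\pm$ are non-degenerate and lie in $V_\pm$, and $\sE_\pm|_{\Sigma_\pm}$ is slope stable. Let $A_{\infty,\pm}$ be the corresponding anti-self-dual (ASD) $\PU(n)$--connection, and $H^1_{A_{\infty,\pm}}\cong H^1(\Sigma_\pm,\sEnd(\sE_\pm|_{\Sigma_\pm}))$ its space of infinitesimal deformations.
\item[\rm(H2)] There is an isomorphism $\bar\fr$ of $\PU(n)$--bundles covering $\fr$ with $\bar\fr^*A_{\infty,-}=A_{\infty,+}$.
\item[\rm(H3)] $\Ext^1(\sE_\pm,\sE_\pm(-\Sigma_\pm))=0$.
\item[\rm(H4)] The restriction maps $\res_\pm\colon\Ext^1(\sE_\pm,\sE_\pm)\to H^1_{A_{\infty,\pm}}$ satisfy
\[
  \im(\res_+)\cap\im(\bar\fr^*\circ\res_-)=\{0\}.
\]
\end{itemize}
Set $S:=(S^1\times\sing\sE_+)\sqcup(S^1\times\sing\sE_-)\subset Y$. Then for all $T\gg1$ there are a smooth $1$--dimensional submanifold $S_T\subset Y$, isotopic to $S$, and an irreducible $G_2$--instanton $A_T$ on a $\PU(n)$--bundle over $(Y\setminus S_T,\phi_T)$ with the following properties.
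\begin{enumerate}
\item Near $S_T$, $|F_{A_T}|$ is comparable to $\mathrm{dist}(\cdot,S_T)^{-2}$. At each $y\in S_T$ the tangent cone of $A_T$ is $A_0$, for some isomorphism $T_yY\cong\R^7$ of $G_2$--structures. The bundle does not extend over any point of $S_T$.
\item There is an $\epsilon>0$, independent of $T$, such that a pair $(S_T,A_T)$ as above also exists for every coclosed $G_2$--structure whose $4$--form $\psi$ satisfies $\|\psi-\psi_T\|_{C^4}\leq\epsilon T^{-3}$.
\item If $S=\emptyset$, then $A_T$ is unobstructed, that is, the operator \eqref{eq:L} is surjective.
\end{enumerate}
\end{theorem}

The pair $(S_T,A_T)$ is exponentially close to the one obtained by cutting and pasting; see \eqref{eq:close}. If $S\neq\emptyset$, then $n=2$. If $S=\emptyset$, then (H3) and (H4) are the hypotheses of \cite{SW}, because $H^1(\sO_{Z_\pm})=H^1(\sO_{Z_\pm}(-\Sigma_\pm))=0$, and we recover their theorem.

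\begin{theorem}
\label{thm:example}
There is a twisted connected sum of building blocks, obtained from a del Pezzo $3$--fold of degree one and from the quadric $3$--fold, to which Theorem~\ref{thm:main} applies with $S$ a single circle. In particular, there is a compact manifold with holonomy $G_2$ which carries an $\mathrm{SO}(3)$ $G_2$--instanton with a non-removable singularity along a smoothly embedded circle.
\end{theorem}

\begin{remark}
One would like to allow arbitrary reflexive sheaves in Theorem~\ref{thm:main}. We do not prove this. By \cite{Wang1}, the linear theory used here cannot extend to any other stable bundle over $\PP^2$. Gutwein and Wang \cite{GW} find the same dichotomy for the virtual dimension in the six-dimensional problem. These results concern the linearised equation, and we do not know whether instantons exist in the excluded cases. Nor do we address what happens if (H3) or (H4) fails.
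\end{remark}

\begin{remark}
The idea of cancelling the obstructions against the forms $i_vF_{A_0}$, which describe translations of the singularity, is taken from \cite{Wang1}. Proposition~\ref{prop:roots} is a special case of the computations in \cite{Wang2}; we include a short proof. Our main analytic result is Proposition~\ref{prop:regularity}. It shows that the required displacement of $S$ is regular enough for the non-linear problem to be solved without loss of derivatives, in contrast with the related problem in \cite{Don2}. Its proof is a decay iteration in the style of Campanato and of Simon \cite{Simon}. The treatment of the neck follows \cite{SW}; see also \cite{Lan}.
\end{remark}

\paragraph{Outline}
Section~\ref{sec:background} collects the results we quote. Section~\ref{sec:linear} develops the linear analysis near a singular circle. In Section~\ref{sec:gluing} we prove Theorem~\ref{thm:gluing}, a gluing theorem with an analytic hypothesis. In Section~\ref{sec:sheaves} we derive that hypothesis from (H3) and (H4), which proves Theorem~\ref{thm:main}. Theorem~\ref{thm:example} is proved in Section~\ref{sec:example}.

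Throughout, $c$ and $\delta$ denote positive constants which do not depend on $T$ and may change from line to line.

\section{Twisted connected sums and singular HYM connections}
\label{sec:background}

\subsection{The twisted connected sum}

Let $(Z,\Sigma)$ be one of the two building blocks. By \cite[Theorem D]{HHN}, $V=Z\setminus\Sigma$ has a Calabi--Yau structure $(\omega,\Omega)$ which converges exponentially, with all derivatives, to the product structure on $\R_+\times S^1\times\Sigma$. The coordinates on the end come from a smooth trivialisation of the fibration near $\Sigma$. Thus $t\in\R_+$ is a positive multiple of $-\log|w|$, where $w$ is a holomorphic coordinate on the base vanishing at $\Sigma$. We give $S^1\times V$ the $G_2$--structure $\rd\beta\wedge\omega+\Re\Omega$, where $\beta$ is the coordinate on $S^1$.

The manifold $Y$ is the union of the regions $\{t_\pm\leq T+1\}\subset Y_\pm$. They are identified along $\{T\leq t_\pm\leq T+1\}$ by setting $t_-=2T+1-t_+$, swapping the two circles, and applying $\fr$. Cutting off yields a $G_2$--structure $\tilde\phi_T$ on $Y$. It equals that of $Y_\pm$ on $\{t_\pm\leq T-1\}$. Elsewhere it differs from the cylindrical one by $O(e^{-\delta T})$ in every $C^k$ norm.

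\begin{theorem}[{Kovalev \cite[Theorem 5.34]{Kov}, Langlais \cite[Section 2.3]{Lan}}]
\label{thm:kovalev}
For $T\gg1$ there is a torsion-free $G_2$--structure $\phi_T$ on $Y$ with $\|\phi_T-\tilde\phi_T\|_{C^k}=O(e^{-\delta T})$ for every $k$.
\end{theorem}

\subsection{The linearised equation}

For a connection $A$ with adjoint bundle $\fg_E$, define an operator on $(\Omega^0\oplus\Omega^1)(\fg_E)$ by
\begin{equation}
\label{eq:L}
  L_A(\xi,a):=\big(\rd_A^*a,\ \rd_A\xi+*(\psi\wedge\rd_Aa)\big).
\end{equation}
On a $G_2$--manifold this is a twisted Dirac operator. If $A$ is the pullback to $S^1\times V$ of a HYM connection over $V$, then it is a $G_2$--instanton, and
\[
  L_A=\tilde I\del_\beta+D_A .
\]
Here $\tilde I$ is a parallel orthogonal complex structure, and $D_A$ is a formally self-adjoint elliptic operator over $V$ which anticommutes with $\tilde I$. We use the following facts from \cite[Section 3.2]{SW}. If $D_A(\xi,\eta\,\rd\beta+a)=0$ over an open subset of $V$, then $\xi$ and $\eta$ are \textbf{harmonic}: $\nabla^*\nabla\xi=\nabla^*\nabla\eta=0$. If $\xi=\eta=0$, then the equation says that $\alpha:=a^{0,1}$ satisfies
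\begin{equation}
\label{eq:dolbeault}
  \delbar\alpha=0\quad\text{and}\quad\delbar^*\alpha=0.
\end{equation}
Recall also that $2\delbar^*\delbar=\nabla^*\nabla$ on sections of $\fg_E^\C$.

For an endomorphism $h$ of the tangent bundle, write $h\cdot\psi:=\frac{\rd}{\rd s}\big|_{s=0}(1+sh)^*\psi$. With $(e_j)$ an orthonormal frame, set
\[
  K_A(h):=\Big(-\sum\nolimits_jF_A(he_j,e_j),\ -*(F_A\wedge h\cdot\psi)\Big).
\]

\begin{prop}
\label{prop:K}
If $A$ is a $G_2$--instanton over a $G_2$--manifold and $u$ is a vector field, then
\[
  L_A(0,i_uF_A)=K_A(\nabla u).
\]
\end{prop}

\begin{proof}
The first component follows from $\rd_A^*F_A=0$. For the second, take the covariant Lie derivative of $F_A\wedge\psi=0$. This gives $\rd_A(i_uF_A)\wedge\psi+F_A\wedge\Lie_u\psi=0$, and $\Lie_u\psi=\nabla u\cdot\psi$.
\end{proof}

We abbreviate $(0,i_uF_A)$ to $i_uF_A$.

\subsection{HYM connections on reflexive sheaves}

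\begin{theorem}[Jacob--Walpuski {\cite[Theorem 1.1]{JW}}]
\label{thm:JW}
Let $\sE$ be a reflexive sheaf over $Z$ which is locally free near $\Sigma$, with $\sE|_\Sigma$ slope stable. Then $\sE$ has a Hermitian metric $H$ over $V\setminus\sing\sE$, with curvature in $L^2_\loc(V)$, whose $\PU(n)$--connection $A$ is HYM. Along the end, $H$ and $A$ converge exponentially, with all derivatives, to a metric on $\sE|_\Sigma$ and its ASD connection $A_\infty$.
\end{theorem}

At each singular point choose holomorphic coordinates $z$ with $\omega=\omega_0+O(r^2)$ and $\Omega=\Omega_0+O(r)$. Here $r:=|z|$, and $(\omega_0,\Omega_0)$ is the standard structure on $\C^3$. The next statement is the main theorem of \cite{JSW} for the stable bundle $T\PP^2(-2)$, in the fixed holomorphic gauge in which it is proved there.

\begin{theorem}[Jacob--Sá Earp--Walpuski \cite{JSW}]
\label{thm:JSW}
Near a non-degenerate singularity, $H$ is conformal to $H_0e^s$, where $s$ is trace-free and $|\nabla^ks|=O(r^{\nu-k})$ for all $k\geq0$ and some $\nu\in(0,1]$. In particular, after applying the isometry $e^{s/2}$,
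\begin{equation}
\label{eq:conical}
  |\nabla^k(A-A_0)|=O(r^{\nu-1-k})\quad\text{for all }k\geq0.
\end{equation}
\end{theorem}

\section{Linear analysis near a singular circle}
\label{sec:linear}

Let $A$ be the pullback to $S^1\times V$ of a connection as in Theorems~\ref{thm:JW} and \ref{thm:JSW}, and let $S=S^1\times\sing\sE$. Fix a small $\rho_0$ such that the coordinates $(\beta,z)$ are defined on $\{r\leq5\rho_0\}$. Extend $r$ to a smooth positive function on the complement of $S$ which is constant outside a slightly larger set. Fix a cut-off function $\chi=\chi(r)$ with $\chi=1$ for $r\leq\rho_0$ and $\chi=0$ for $r\geq2\rho_0$. We write $F_0,L_0,D_0,K_0$ for the objects associated with $A_0$ over flat $\R^7$. \emph{Differential operators are always applied on the complement of the singular set}, in the sense of distributions.

\subsection{The operator on the cone}

Like every Dirac operator on a cone, $D_0$ is the composition of $\del_r-r^{-1}P$ with an orthogonal bundle map, where $P$ is a self-adjoint elliptic operator over $S^5$. Solutions of $D_0b=0$ which are homogeneous of degree $\lambda$, so that $|b|$ scales like $r^\lambda$, correspond to $\lambda$--eigensections of $P$.

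\begin{prop}
\label{prop:roots}
The only eigenvalue of $P$ in $(-3,-1]$ is $-2$. The corresponding homogeneous solutions are the forms $i_vF_0$ with $v\in\C^3$, and $v\mapsto i_vF_0$ is injective.
\end{prop}

\begin{proof}
A harmonic section of $\fg_E^\C$ which is homogeneous of degree $\kappa\in(-4,0]$ vanishes. Indeed, its restriction to $S^5$ is an eigensection of $\nabla^*\nabla$ with eigenvalue $\kappa(\kappa+4)\leq0$, and $A_0$ has no parallel sections. Hence a homogeneous solution of degree $\lambda\in(-3,-1]$ is given by a solution $\alpha$ of \eqref{eq:dolbeault}.

The circle of unit scalars acts on the space of these $\alpha$. Let $\alpha\neq0$ have weight $l\in\Z$, so that pulling back by $\zeta\in\C^*$ multiplies it by $|\zeta|^{\lambda+1-l}\zeta^l$. Put $s:=i_{\bar e}\alpha$, where $\bar e:=\sum\bar z_j\del_{\bar z_j}$. Cartan's formula gives
\[
  \delbar s=\tfrac12(\lambda+1-l)\alpha .
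\]
Thus $s$ is harmonic and homogeneous of degree $\lambda+1\in(-2,0]$. It follows that $s=0$ and $\lambda+1=l\in\{-1,0\}$. Therefore $\alpha$ descends to a $\delbar$--closed $(0,1)$--form on $\PP^2$ with values in $\sEnd_0(T\PP^2)(l)$. This form is not exact, because a primitive would be harmonic and homogeneous of degree $l$.

By stability, Serre duality and Riemann--Roch, $H^1(\PP^2,\sEnd_0(T\PP^2)(l))$ has dimension $3-3\binom{l+2}{2}$ for $l\in\{-1,0\}$. So $\lambda=-2$, and the eigenspace has real dimension at most $6$. By Proposition~\ref{prop:K} it contains each $i_vF_0$. If $i_vF_0=0$, then the Bianchi identity shows that $|F_0|$ is invariant under translation by $v$. As $|F_0|$ is a positive multiple of $r^{-2}$, this forces $v=0$.
\end{proof}

Choose $\mu_0\in(0,\frac12]$ with $\spec P\cap(-1,\mu_0-1]=\emptyset$, and fix
\[
  0<\mu<\min\{\mu_0,\nu\}.
\]
For sections over a fixed ball centred at $0\in\C^3$ set $\|b\|_{[\lambda]}^2:=\int|b|^2r^{-2\lambda-6}$. Note that $\|\cdot\|_{[-3]}$ is the $L^2$ norm. The following is standard; cf.\ \cite{LM}.

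\begin{lemma}
\label{lem:ode}
Let $\lambda<\lambda'$ and $\lambda'\notin\spec P$. If $\|b\|_{[\lambda]}+\|D_0b\|_{[\lambda'-1]}\leq1$, then
\[
  b=b'+\sum_{\lambda<\kappa<\lambda'}r^\kappa b_\kappa
  \quad\text{with}\quad Pb_\kappa=\kappa b_\kappa
  \quad\text{and}\quad\|b'\|_{[\lambda']}+\sum\|b_\kappa\|\leq c.
\]
This decomposition is unique, and hence linear in $b$.
\end{lemma}

\begin{proof}
Expand in eigensections of $P$. Each coefficient solves an equation $y'-\kappa y/r=g$. By Hardy's inequality there is a particular solution whose $[\lambda']$--norm is at most $|\kappa-\lambda'|^{-1}\|g\|_{[\lambda'-1]}$. It differs from $y$ by a multiple of $r^\kappa$ with finite $[\lambda]$--norm, which must vanish unless $\kappa>\lambda$. For $\kappa>\lambda'$ we have $\|r^\kappa\|_{[\lambda']}\leq c\|r^\kappa\|_{[\lambda]}$ uniformly in $\kappa$, so these terms can be included in $b'$.
\end{proof}

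\subsection{$L^2$ estimates}

For $y=(\beta_0,0)\in S$ set
\[
  Q_\rho(y):=\{|\beta-\beta_0|<\rho,\ r<\rho\}\quad\text{and}\quad\|b\|_\rho:=\rho^{-7/2}\|b\|_{L^2(Q_\rho(y))}.
\]

\begin{prop}
\label{prop:L2}
If $b$ has compact support in $S^1\times V$, possibly meeting $S$, and $b,L_Ab\in L^2$, then
\begin{equation}
\label{eq:pythagoras}
  \|L_Ab\|_{L^2}^2=\|\del_\beta b\|_{L^2}^2+\|D_Ab\|_{L^2}^2 .
\end{equation}
If $\rho\leq\rho_0$ and $b,L_Ab\in L^2(Q_\rho(y))$, then
\begin{equation}
\label{eq:hardy}
  \rho^{1/2}\|r^{-1/2}b\|_{\rho/2}+\rho\|\del_\beta b\|_{\rho/2}\leq c\big(\|b\|_\rho+\rho\|L_Ab\|_\rho\big).
\end{equation}
The estimate \eqref{eq:hardy} also holds for $L_0$, for all $\rho$.
\end{prop}

\begin{proof}
First let $b$ be a section over $V$, supported in $\{r<\rho\}$, with $b,D_Ab\in L^2$. We claim that
\begin{equation}
\label{eq:slice}
  \rho^{1/2}\|r^{-1/2}b\|_{L^2}\leq c\big(\|b\|_{L^2}+\rho\|D_Ab\|_{L^2}\big).
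\end{equation}
Rescaling to $\rho=1$ preserves the bounds \eqref{eq:conical}, so $|D_Ab-D_0b|\leq cr^\nu(|\nabla b|+r^{-1}|b|)$. Let $\lambda\in[-3,-\frac52)$ and $\lambda':=\min\{\lambda+\nu,-\frac52\}$. Interior estimates on dyadic annuli give
\[
  \|D_0b\|_{[\lambda'-1]}\leq c\big(\|b\|_{[\lambda]}+\|D_Ab\|_{L^2}\big).
\]
By Proposition~\ref{prop:roots} and Lemma~\ref{lem:ode}, the right-hand side also bounds $\|b\|_{[\lambda']}$. Starting from $\lambda=-3$, we reach $\lambda'=-\frac52$ in finitely many steps. This is \eqref{eq:slice}.

It follows that $\langle D_Ab,b'\rangle_{L^2}=\langle b,D_Ab'\rangle_{L^2}$ for compactly supported $b,b'$ over $V$ with $b,b',D_Ab,D_Ab'\in L^2$. Indeed, cutting off at distance $\epsilon$ from $\sing\sE$ causes an error of at most
\begin{equation}
\label{eq:cutoff}
  c\int_{\epsilon\leq r\leq2\epsilon}r^{-1}|b||b'|,
\end{equation}
which tends to zero.

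Now let $b$ be as in the first assertion, and rescale so that $S^1$ has length $2\pi$. The Fourier coefficients $b_k$ of $b$ satisfy $(ik\tilde I+D_A)b_k=(L_Ab)_k$, so $D_Ab_k\in L^2$. The operator $i\tilde I$ is Hermitian and anticommutes with $D_A$. By the previous paragraph, $\Re\langle i\tilde Ib_k,D_Ab_k\rangle_{L^2}=0$. Hence $\|(L_Ab)_k\|^2=k^2\|b_k\|^2+\|D_Ab_k\|^2$, and summing over $k$ proves \eqref{eq:pythagoras}.

To obtain \eqref{eq:hardy}, multiply $b$ by a smooth function supported in $Q_\rho(y)$ and equal to $1$ on $Q_{\rho/2}(y)$. Then apply \eqref{eq:pythagoras}, and \eqref{eq:slice} for each $\beta$. The same proof works for $L_0$.
\end{proof}

By \eqref{eq:hardy}, the $L^2$ norm cannot concentrate near $S$. Together with interior estimates and Rellich's theorem, this shows that a sequence with $b_i$ and $L_Ab_i$ bounded in $L^2_\loc$ has a subsequence converging in $L^2_\loc$, \emph{including across $S$}. The same holds for a sequence of rescalings of $A$.

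\subsection{Moving the singular set}

Let $\mathfrak m$ be the orthogonal complement of $\mathfrak{su}(3)$ in $\fg_2\subset\End(\R^7)$. Since $G_2/\SU(3)=S^6$, for each $w\in\C^3$ there is a unique $m(w)\in\mathfrak m$ with $m(w)\del_\beta=w$. We have
\begin{equation}
\label{eq:kerK}
  K_0(h)=0\quad\text{for all }h\in\mathfrak m\oplus\R\,(\rd\beta\otimes\del_\beta).
\end{equation}
For $h\in\mathfrak m$ this holds because $h\cdot\psi=0$ and the $2$--form part of $F_0$ lies in $\mathfrak{su}(3)$. For $h=\rd\beta\otimes\del_\beta$, apply Proposition~\ref{prop:K} to $u=\beta\del_\beta$, for which $i_uF_0=0$.

Given a point $y$ on the axis $\{z=0\}$, let $\cP$ be the space of vector fields
\[
  u(y')=v+m(w)(y'-y)\quad\text{with }v,w\in\C^3,
\]
and set $|u|_\rho:=\rho^{-2}|v|+\rho^{-1}|w|$. The space $\cP$ does not depend on $y$. If $u\in\cP$ and $i_uF_0=0$, then the flow of the Killing field $u$ preserves $|F_0|$. It then preserves the axis, so $u=0$. By scaling and \eqref{eq:conical}, after decreasing $\rho_0$,
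\begin{equation}
\label{eq:norms}
  c^{-1}|u|_\rho\leq\|i_uF_A\|_\rho\leq c|u|_\rho\quad\text{for }u\in\cP\text{ and }\rho\leq\rho_0 .
\end{equation}
Moreover, by Proposition~\ref{prop:K}, \eqref{eq:conical} and \eqref{eq:kerK},
\begin{equation}
\label{eq:almost}
  |L_A(i_uF_A)|\leq c|u|_1\,r^{\nu-2}\quad\text{on }Q_{\rho_0}(y),\text{ for }u\in\cP .
\end{equation}

\begin{lemma}
\label{lem:model}
Suppose $L_0b=0$ on $Q_1(0)$ and $\|b\|_1\leq1$. Then there is a $u\in\cP$ with $|u|_1\leq c$ and $\|b-i_uF_0\|_\theta\leq c\,\theta^{\mu_0-1}$ for all $\theta\leq\frac12$.
\end{lemma}

\begin{proof}
Since $\del_\beta$ commutes with $L_0$, repeated use of \eqref{eq:hardy} and interior estimates bounds every $\del_\beta^kb$ in $L^2(Q_{3/4})$. By Sobolev's inequality in $\beta$, every $\del_\beta^kb$ is bounded in $\|\cdot\|_{[-3]}$ on each slice $\{\beta\}\times\{r<\frac12\}$ with $|\beta|\leq\frac12$. The bounds below are likewise uniform in $\beta$ and hold for each $\beta$--derivative.

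Apply Lemma~\ref{lem:ode} to the equation $D_0b=-\tilde I\del_\beta b$, first with $(\lambda,\lambda')=(-3,-\frac52)$ and then with $(\lambda,\lambda')=(-\frac52,-\frac32)$. By Proposition~\ref{prop:roots},
\[
  b=i_{v(\beta)}F_0+b'\quad\text{with }v\text{ smooth and }|v|+\|b'\|_{[-3/2]}\leq c.
\]
Set $u^\sharp(\beta,z):=v(\beta)+m(v'(\beta))z$ and $b'':=b-i_{u^\sharp}F_0$. Then $\|b''\|_{[-3/2]}\leq c$. Since $\nabla u^\sharp=m(v'(\beta))+O(r)$, it follows from \eqref{eq:kerK} that
\[
  D_0b''=-\tilde I\del_\beta b''-K_0(\nabla u^\sharp)=-\tilde I\del_\beta b''+O(r^{-1}).
\]
This is bounded in $\|\cdot\|_{[-3/2]}$, hence in $\|\cdot\|_{[\mu_0-2]}$. As $P$ has no eigenvalue in $(-\frac32,\mu_0-1]$, Lemma~\ref{lem:ode} gives $\|b''\|_{[\mu_0-1]}\leq c$. Integrating over $\beta$ yields $\|b''\|_\theta\leq c\,\theta^{\mu_0-1}$.

Finally, let $u\in\cP$ be the first order Taylor polynomial of $u^\sharp$ at $0$. Then $|u-u^\sharp|\leq c\theta^2$ on $Q_\theta$, so $\|i_{u-u^\sharp}F_0\|_\theta\leq c$.
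\end{proof}

We now introduce the function spaces. Let $\|b\|_{C^{k,\mu}_\lambda}$ be the supremum, over all points $y\notin S$, of $r(y)^{-\lambda}$ times the scale-invariant $C^{k,\mu}$ norm of $b$ on the ball of radius $r(y)/4$ around $y$. Without a subscript, $C^{k,\mu}$ denotes the ordinary Hölder space across $S$. Let $\cU$ be the Banach space of vector fields supported in $\{r\leq2\rho_0\}$ with finite norm
\[
  \|u\|_\cU:=\|u\|_{C^{1,\mu}}+\|\nabla^2u\|_{C^{0,\mu}_{\mu-1}}.
\]

Fix an even $\varphi\in C^\infty_0(\R)$ with $\int\varphi=1$ and put $\varphi_r:=r^{-1}\varphi(\cdot/r)$. For $v\in C^{1,\mu}(S,\C^3)$ and $k\in C^{0,\mu}(S,\Hom_\R(\C^3,\R^7))$ define the Whitney extension
\[
  \mathsf E(v,k)(\beta,z):=\chi(r)\big((\varphi_r*v)(\beta)+(\varphi_r*k)(\beta)\,z\big).
\]
Along $S$, the field $u=\mathsf E(v,k)$ satisfies $u=v$, $\del_\beta u=v'$ and $\del_zu=k$. Differentiating under the integral, and using that $\varphi$ is even, gives $|\nabla^ju|\leq cr^{1+\mu-j}(\|v\|_{C^{1,\mu}}+\|k\|_{C^{0,\mu}})$ for $j=2,3$. Hence $\mathsf E$ is a bounded linear map into $\cU$.

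\begin{lemma}
\label{lem:K}
Let $h$ be a $C^{0,\mu}$ endomorphism field supported in $\{r\leq2\rho_0\}$ with $K_0(h(y))=0$ for all $y\in S$. Then $\|K_A(h)\|_{C^{0,\mu}_{\mu-2}}\leq c\|h\|_{C^{0,\mu}}$.
\end{lemma}

\begin{proof}
Let $h_0(\beta,z):=h(\beta,0)$. Then $K_A(h)=K_A(h-h_0)+(K_A-K_0)(h_0)$. In the first term, $h-h_0\in C^{0,\mu}_\mu$ and the coefficients of $K_A$ lie in $C^{0,\mu}_{-2}$. In the second, $h_0\in C^{0,\mu}_0$ and the coefficients of $K_A-K_0$ lie in $C^{0,\mu}_{\nu-2}$.
\end{proof}

\begin{prop}
\label{prop:regularity}
Suppose that $b\in L^2$ and $L_Ab\in C^{0,\mu}_{\mu-2}$ over $\{r<4\rho_0\}$. Then there is a $v\in C^{1,\mu}(S,\C^3)$ such that $u:=\mathsf E(v,m(v')|_{\C^3})$ and $\ua:=b-i_uF_A$ satisfy
\[
  \|u\|_\cU+\|\ua\|_{C^{1,\mu}_{\mu-1}(\{r<3\rho_0\})}\leq c\big(\|b\|_{L^2}+\|L_Ab\|_{C^{0,\mu}_{\mu-2}}\big).
\]
The map $b\mapsto v$ is linear and commutes with translation in $\beta$.
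\end{prop}

\begin{proof}
Normalise so that the sum in parentheses is $1$. The proof has three steps.

\setcounter{step}{0}
\begin{step}
There are $\theta,\epsilon,\rho_*\in(0,1)$ with the following property. Let $y\in S$ and $\rho\leq\rho_*$, and let $\tilde b$ be a section with $N:=\|\tilde b\|_\rho+\epsilon^{-1}\rho\|L_A\tilde b\|_\rho<\infty$. Then there is a $u\in\cP$ with
\[
  |u|_\rho\leq cN\quad\text{and}\quad\|\tilde b-i_uF_A\|_{\theta\rho}\leq\tfrac12\theta^{\mu-1}N.
\]
\end{step}

Take $c$ from Lemma~\ref{lem:model}, and choose $\theta\leq\frac14$ with $c\,\theta^{\mu_0-1}\leq\frac14\theta^{\mu-1}$. Suppose the claim fails along sequences $\epsilon_i,\rho_i\to0$. Rescale to $\rho_i=1$ and normalise $N=1$. The rescaled operators converge to $L_0$ away from the axis, and the rescaled curvatures converge to $F_0$ in $L^2(Q_1)$. By the compactness noted after Proposition~\ref{prop:L2}, a subsequence of the sections converges in $L^2(Q_{1/2})$, and weakly in $L^2(Q_1)$, to a solution of $L_0\tilde b=0$ with $\|\tilde b\|_1\leq1$. The element $u$ provided by Lemma~\ref{lem:model} then has the required properties for large $i$, a contradiction.

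\begin{step}
For each $y\in S$ there is a unique $u_y\in\cP$ with
\begin{equation}
\label{eq:jet}
  |u_y|_1\leq c\quad\text{and}\quad\|b-i_{u_y}F_A\|_\rho\leq c\rho^{\mu-1}\quad\text{for all }\rho\leq\rho_0.
\end{equation}
\end{step}

Set $\rho_k:=\theta^{k-1}\rho_*$ for $k\geq1$, and $u_1:=0$. Given $u_k\in\cP$, put $b_k:=b-i_{u_k}F_A$ and
\[
  M_k:=\rho_k^{1-\mu}\big(\|b_k\|_{\rho_k}+\epsilon^{-1}\rho_k\|L_Ab_k\|_{\rho_k}\big).
\]
Applying Step 1 to $b_k$ yields $u_{k+1}\in\cP$ with
\[
  |u_{k+1}-u_k|_{\rho_k}\leq c\rho_k^{\mu-1}M_k\quad\text{and}\quad\rho_{k+1}^{1-\mu}\|b_{k+1}\|_{\rho_{k+1}}\leq\tfrac12M_k.
\]
In particular, $|u_{k+1}-u_k|_1\leq c\rho_k^\mu M_k$, so $|u_{k+1}|_1\leq c\max_{j\leq k}M_j$. By \eqref{eq:almost}, and since $\|L_Ab\|_\rho\leq c\rho^{\mu-2}$,
\[
  M_{k+1}\leq\tfrac12M_k+c+c\rho_k^{\nu-\mu}\max_{j\leq k}M_j .
\]
We have $M_1\leq c$ and $\sum_k\rho_k^{\nu-\mu}<\infty$. Hence $M_k\leq c$ for all $k$. Therefore $u_k$ converges to some $u_y$, and $|u_y-u_k|_{\rho_k}\leq c\rho_k^{\mu-1}$. With \eqref{eq:norms} this proves \eqref{eq:jet}. Uniqueness also follows from \eqref{eq:norms}, because $|u|_\rho=O(\rho^{\mu-1})$ forces $u=0$.

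\begin{step}
We complete the proof.
\end{step}

Write $u_y(y')=v(y)+m(w(y))(y'-y)$. By uniqueness, $v$ depends linearly on $b$ and equivariantly under translation. Let $y,y'\in S$ have coordinates $\beta,\beta'$ with $\rho:=2|\beta'-\beta|\leq\rho_0$. Since $Q_{\rho/2}(y')\subset Q_\rho(y)$, we can compare \eqref{eq:jet} at the two points using \eqref{eq:norms}. This gives
\[
  |v(y')-v(y)-(\beta'-\beta)w(y)|\leq c\rho^{1+\mu}\quad\text{and}\quad|w(y')-w(y)|\leq c\rho^\mu.
\]
So $v'=w$ and $\|v\|_{C^{1,\mu}}\leq c$, whence $\|u\|_\cU\leq c$.

The first order Taylor polynomial of $u$ at $y$ is $u_y$. Thus $|u-u_y|\leq c\rho^{1+\mu}$ on $Q_\rho(y)$, and \eqref{eq:jet} implies $\|\ua\|_\rho\leq c\rho^{\mu-1}$ for all $y\in S$ and $\rho\leq\rho_0$. Along $S$ we have $\nabla u=m(v')$. By Lemma~\ref{lem:K} and \eqref{eq:kerK}, $L_A\ua=L_Ab-K_A(\nabla u)$ is bounded in $C^{0,\mu}_{\mu-2}$. Interior Schauder estimates, on balls of radius comparable to $r$, now bound $\ua$ in $C^{1,\mu}_{\mu-1}$.
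\end{proof}

\section{Gluing singular $G_2$--instantons}
\label{sec:gluing}

Let $A$ be as in Section~\ref{sec:linear}. Denote by $\cT_A$ the space of solutions of $L_Ab=0$ over $(S^1\times V)\setminus S$ which are square-integrable near $S$ and bounded along the end.

Along the end, $L_A$ is exponentially close to an operator $J(\del_t-\hat D)$. Here $J$ is an orthogonal bundle map and $\hat D$ is self-adjoint and elliptic over $T^2\times\Sigma$. Since $A_\infty$ is irreducible, $\ker\hat D$ consists of the pullbacks of elements of $H^1_{A_\infty}\subset\Omega^1(\Sigma,\fg_E)$. Each $b\in\cT_A$ converges exponentially, with all derivatives, to a limit
\[
  \iota(b)\in H^1_{A_\infty}.
\]
These facts involve only the end and are proved in \cite[Sections 3.1--3.3 and 4]{SW}.

\begin{theorem}
\label{thm:gluing}
Suppose that $\sE_\pm$ satisfy {\rm(H1)} and {\rm(H2)}, and let $A_\pm$ be given by Theorem~\ref{thm:JW}. Suppose that
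\begin{equation}
\label{eq:transverse}
  b_\pm\in\cT_{A_\pm}\text{ and }\iota(b_+)=\bar\fr^*\iota(b_-)\quad\Longrightarrow\quad b_+=0\text{ and }b_-=0.
\end{equation}
Then the conclusions of Theorem~\ref{thm:main} hold.
\end{theorem}

\begin{proof}
Glue the bundles using $\bar\fr$, and cut off $A_\pm-A_{\infty,\pm}$ in $\{T-1\leq t_\pm\leq T\}$. This gives a connection over $Y\setminus S$, which in this proof we call $A$; its curvature is $F$. The Hodge star, the norms and the operator $L_A$ refer to $\tilde\phi_T$, and $\tilde\psi:=*\tilde\phi_T$. The form $F\wedge\tilde\psi$ is supported in the middle of the neck and is $O(e^{-\delta T})$ in every $C^k$ norm. Let $L_T:=\frac12(L_A+L_A^*)$, where $L_A^*$ is the formal adjoint. Then $L_T-L_A$ is an operator of order zero with the same support and the same bound.

\setcounter{step}{0}
\begin{step}
For $T\gg1$, the operator $L_T$ with domain $\{b\in L^2:L_Tb\in L^2\}$ is invertible, and $\|L_T^{-1}f\|_{L^2}\leq cT\|f\|_{L^2}$.
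\end{step}

This operator is the adjoint of its restriction to $C^\infty_0(Y\setminus S)$. It is symmetric, because \eqref{eq:hardy} shows that the cut-off error \eqref{eq:cutoff} tends to zero. Hence it is self-adjoint. Its domain embeds compactly into $L^2$, so its spectrum is discrete. If the claim fails, there are $T_i\to\infty$ and eigensections
\[
  L_{T_i}b_i=\lambda_ib_i\quad\text{with}\quad T_i\lambda_i\to0\quad\text{and}\quad\sup_{y\in Y}\|b_i\|_{L^2(B_1(y))}=1.
\]
After passing to a subsequence, $b_i$ converges in $L^2_\loc(Y_\pm)$ to some $b_\pm\in\cT_{A_\pm}$. The convergence is smooth on compact sets disjoint from $S$.

On the neck put $t:=t_+$ and $d(t):=\min\{t,2T_i+1-t\}$. Where $d\geq c$, all derivatives of $b_i$ are uniformly bounded. Therefore
\[
  \|(\del_t-\hat D)b_i(t)\|\leq c\big(e^{-\delta d(t)}+|\lambda_i|\big)
\]
in $L^2(T^2\times\Sigma)$. Write $b_i=b_i^0+b_i^\perp$ with $b_i^0(t)\in\ker\hat D$ and $b_i^\perp(t)\perp\ker\hat D$. Integrating the kernel component gives
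\[
  \|b_i^0(t)-b_i^0(t')\|\leq c\big(e^{-\delta R}+T_i|\lambda_i|\big)\quad\text{whenever }d(t),d(t')\geq R.
\]
Apply Duhamel's formula to the negative spectral part of $b_i^\perp$ from the left end of the neck, and to the positive part from the right end. This gives
\[
  \|b_i^\perp(t)\|\leq c\big(e^{-\delta d(t)}+|\lambda_i|\big).
\]
Letting first $i\to\infty$ and then $R\to\infty$, we find $\iota(b_+)=\bar\fr^*\iota(b_-)$. By \eqref{eq:transverse}, $b_\pm=0$. So $b_i\to0$ in $L^2$ outside $\{d\geq R\}$, and the two estimates show that $\limsup_i\sup_{d(t)\geq R}\|b_i(t)\|\leq ce^{-\delta R}$. For large $R$ this contradicts the normalisation.

\begin{step}
We construct a right inverse of the linearised equation, in which $S$ is allowed to move.
\end{step}

Let $\mathcal H$ be the space of $C^{0,\mu}$ sections of $\End(TY)$ supported in $\{r\leq2\rho_0\}$. Set
\[
  \cX:=\cU\oplus C^{1,\mu}_{\mu-1}\quad\text{and}\quad\cF:=C^{0,\mu}_{\mu-2}\oplus\mathcal H,
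\]
where the weighted spaces consist of sections of $(\Lambda^0\oplus\Lambda^1)\otimes\fg_E$ over $Y\setminus S$. For $(u,\ua)\in\cX$ and $(f,h)\in\cF$ put
\[
  \mathbf L(u,\ua):=L_T(\ua-i_uF)=L_T\ua-K_A(\nabla u)\quad\text{and}\quad j(f,h):=f+K_A(h).
\]
We claim that there is a linear map $G\colon\cF\to\cX$ with
\begin{equation}
\label{eq:G}
  \mathbf LG=j\quad\text{and}\quad\|G\|\leq cT^{3/2}.
\end{equation}

Given $(f,h)$, write $h\del_\beta=w+s\del_\beta$ along $S$, with $w\in\C^3$ and $s\in\R$. Then $k:=h-m(w)-s\,\rd\beta\otimes\del_\beta$ annihilates $\del_\beta$. Set $u_1:=-\mathsf E(0,k|_{\C^3})$. Along $S$ we have $h+\nabla u_1=h-k$, which lies in $\ker K_0$ by \eqref{eq:kerK}. By Lemma~\ref{lem:K},
\[
  f':=f+K_A(h+\nabla u_1)
\]
is bounded in $C^{0,\mu}_{\mu-2}$ by $c\|(f,h)\|_\cF$. The volume of $Y$ is $O(T)$, so Step 1 bounds $b:=L_T^{-1}f'$ in $L^2$ by $cT^{3/2}\|(f,h)\|_\cF$. Use Proposition~\ref{prop:regularity} near $S$, and Schauder estimates elsewhere, to write $b=\ua+i_{u_2}F$. Then $G(f,h):=(u_1-u_2,\ua)$ satisfies \eqref{eq:G}.

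\begin{step}
We solve the non-linear equation.
\end{step}

Let $\psi$ be a smooth closed $4$--form with
\[
  \eta:=\|\psi-\psi_T\|_{C^4}+e^{-\delta T}\leq2\epsilon T^{-3},
\]
where $\epsilon$ will be chosen below. For small $u\in\cU$, the formula $\Phi_u(y):=y+u(y)$ in the coordinates $(\beta,z)$ defines a $C^{1,\mu}$ diffeomorphism of $Y$, which is $C^{2,\mu}_\loc$ away from $S$. Put $\psi_u:=\Phi_u^*\psi$. We look for $x=(u,\xi,a)\in\cX$ with
\begin{equation}
\label{eq:nonlinear}
  \rd_A^*(a-i_uF)=0\quad\text{and}\quad\rd_{A+a}\xi+*(F_{A+a}\wedge\psi_u)=0.
\end{equation}

Set $\sigma_u:=\psi_u-\tilde\psi-\Lie_u\tilde\psi$. The map $h\mapsto h\cdot\tilde\psi$ is an isomorphism from $\fg_2^\perp\subset\End(TY)$ to $\Lambda^4$. So there is a unique $h_u\in\mathcal H$ with values in $\fg_2^\perp$ and $h_u\cdot\tilde\psi=-\chi\sigma_u$. Since the $2$--form part of $F$ lies in $\fg_2$ near $S$, we have $K_A(h_u)=(0,*(F\wedge\chi\sigma_u))$. Expanding \eqref{eq:nonlinear} shows that it is equivalent to
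\[
  \mathbf Lx+j\cR(x)=0,
\]
where $\cR(x):=\big((0,q(x))+(L_A-L_T)(\xi,a),\,h_u\big)$ and
\[
  q(x):=*\Big(F\wedge\tilde\psi+(1-\chi)F\wedge\sigma_u+\rd_Aa\wedge(\psi_u-\tilde\psi)+\tfrac12[a\wedge a]\wedge\psi_u\Big)+[a,\xi].
\]

We have $\psi_u(y)=(1+\rd u)^*\psi(y+u(y))$. Hence $u\mapsto\psi_u$ is a smooth map from a ball in $\cU$ to $C^{0,\mu}$, whose first two derivatives are bounded in terms of $\|\psi\|_{C^4}$. At $u=0$, the map $u\mapsto\sigma_u$ has value $\psi-\tilde\psi$ and derivative $u\mapsto\Lie_u(\psi-\tilde\psi)$. Both are $O(\eta)$ by Theorem~\ref{thm:kovalev}. Multiplication is bounded as a map
\[
  C^{0,\mu}\times C^{0,\mu}_{\mu-2}\to C^{0,\mu}_{\mu-2}
  \quad\text{and}\quad
  C^{1,\mu}_{\mu-1}\times C^{1,\mu}_{\mu-1}\to C^{0,\mu}_{\mu-2}.
\]
Consequently, $\cR$ is a smooth map from a fixed ball in $\cX$ to $\cF$, and
\[
  \|\cR(0)\|\leq c\eta\quad\text{and}\quad\|\cR(x)-\cR(x')\|\leq c\big(\eta+\|x\|+\|x'\|\big)\|x-x'\|.
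\]
Choose $\epsilon_1>0$ small and then $\epsilon$ much smaller. By \eqref{eq:G}, $-\cR\circ G$ maps the closed ball of radius $\epsilon_1T^{-3}$ in $\cF$ to itself, with Lipschitz constant at most $\frac12$. Its fixed point $\zeta$ satisfies $\|\zeta\|\leq c\eta$, and $x:=G\zeta$ solves \eqref{eq:nonlinear}. For $\psi=\psi_T$ we obtain, with a smaller $\delta$,
\begin{equation}
\label{eq:close}
  \|u\|_{C^{1,\mu}}+\|a\|_{C^{1,\mu}_{\mu-1}}=O(e^{-\delta T}).
\end{equation}

\begin{step}
The connection $A_T:=(\Phi_u)_*(A+a)$ is an irreducible $G_2$--instanton over the complement of $S_T:=\Phi_u(S)$.
\end{step}

Put $B:=A+a$. Let $\chi_\varrho$ vanish for $r\leq\varrho$ and equal $1$ for $r\geq2\varrho$, with $|\rd\chi_\varrho|\leq c/\varrho$. By the Bianchi identity and $\rd\psi_u=0$, the form $*(F_B\wedge\psi_u)$ is $L^2$--orthogonal to $\rd_B(\chi_\varrho\xi)$. So \eqref{eq:nonlinear} gives
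\[
  \int\chi_\varrho|\rd_B\xi|^2\leq\int|\rd\chi_\varrho||\xi||\rd_B\xi|=O(\varrho^{2+2\mu}).
\]
Thus $\rd_B\xi=0$ and $F_B\wedge\psi_u=0$, that is, $F_{A_T}\wedge\psi=0$. The connection $A_T$ is of class $C^{1,\mu}_\loc$. By elliptic regularity it is smooth in local Coulomb gauges, and these define a smooth structure on the bundle. On a copy of $\Sigma_+$ in the middle of the neck, $A_T$ is $C^0$--close to the irreducible connection $A_{\infty,+}$. So it is irreducible.

If $S=\emptyset$ and $\psi=\psi_T$, then $L_{A_T}$ differs from $L_T$ by $O(e^{-\delta T})$ as an operator $C^{1,\mu}\to C^{0,\mu}$. By \eqref{eq:G} it is surjective.

\begin{step}
The singularities of $A_T$ are as described in Theorem~\ref{thm:main}.
\end{step}

Near $S$ we have $F_B=F_0+O(r^{\mu-2})$, which gives the claim about $|F_{A_T}|$. The bundle over a small $5$--sphere linking $S_T$ is associated with $\SU(2)\to\SU(3)\to S^5$. It represents the non-zero element of $\pi_4(\SU(2))=\pi_4(\PU(2))=\Z/2$, so it does not extend.

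Let $y\in S$ and $g:=\rd\Phi_u(y)$. Under rescaling at $y$, $B$ converges to $A_0$ and $\Phi_u$ converges to $g$. Hence the tangent cone of $A_T$ at $\Phi_u(y)$ is $g_*A_0$, and $F_0\wedge g^*\psi=0$. By $\SU(3)$--invariance, the $2$--form components of $F_0$ span the space $\Lambda^{1,1}_0$ of real primitive $(1,1)$--forms on $\C^3$. The $4$--forms on $\R^7$ which annihilate $\Lambda^{1,1}_0$ are the forms $\sigma_4+\rd\beta\wedge\sigma_3$ with $*_{\C^3}\sigma_4\perp\Lambda^{1,1}_0$ and $\sigma_3$ of type $(3,0)+(0,3)$. They make up a space $W$ of dimension $7+2=9$.

Let $\Gamma$ be the group of linear maps $(\beta,z)\mapsto(c_1\beta+\ell(z),c_2z)$ with $c_1>0$, $c_2\in\C^*$ and $\ell\in\Hom_\R(\C^3,\R)$. It has dimension $9$ and preserves $A_0$ and $W$. Its Lie algebra meets $\fg_2$ trivially, so the orbit of the standard $4$--form $\psi_0$ is open in $W$. Since $g^*\psi\in W$ is close to $\psi_0$, there is a $\gamma\in\Gamma$ close to the identity with $(g\gamma)^*\psi=\psi_0$. Then $g\gamma$ is an isomorphism of $G_2$--structures, and $(g\gamma)_*A_0=g_*A_0$.

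\begin{step}
$S_T$ is smooth.
\end{step}

We use the parameter trick of \cite{Ang}. Fix $T$. Let $\tau_s$ be the flow of $\chi_1(r)\del_\beta$, where $\chi_1=1$ for $r\leq4\rho_0$ and $\chi_1=0$ for $r\geq5\rho_0$. It lifts to the bundle, and $\tau_s^*$ acts on $\cX$ and $\cF$, with uniform bounds for $|s|\leq1$. Let $G_s$, $\cR_s$ and $L_{T,s}$ be the conjugates of $G$, $\cR$ and $L_T$ by $\tau_s^*$.

The map $\cR_s$ is given by the formula for $\cR$ with the background data pulled back by $\tau_s$. On $\{r\leq4\rho_0\}$ this changes only the smooth form $\psi$. Hence $\cR_s(x)$ is smooth in $(s,x)$. Apart from $L_T^{-1}$, every operation in the definition of $G$ commutes with $\tau_s^*$. So $G_s$ is obtained from $G$ by replacing $L_T^{-1}$ with
\[
  L_{T,s}^{-1}=L_T^{-1}\big(1+(L_{T,s}-L_T)L_T^{-1}\big)^{-1}.
\]
The first order operator $L_{T,s}-L_T$ is supported away from $S$, is smooth in $s$, and vanishes at $s=0$. Therefore $G_s$ is smooth in $s$, in operator norm, for small $s$.

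For small $s$, the map $-\cR_s\circ G_s$ is still a contraction on the ball from Step 3. Its fixed point is $\tau_s^*\zeta$, which lies in the interior of that ball if $\epsilon\ll\epsilon_1$. The fixed point depends smoothly on $s$. Hence so does $G_s\tau_s^*\zeta=\tau_s^*x\in\cX$. Evaluating $\tau_s^*u$ at a point of $S$ shows that $u|_S$ is smooth. As $u|_S$ is $C^1$--small, $S_T$ is a smooth submanifold isotopic to $S$.
\end{proof}

\section{From reflexive sheaves to singular $G_2$--instantons}
\label{sec:sheaves}

It remains to compare $\cT_A$ with the deformations of the sheaf. For vector bundles this is done in \cite[Section 4]{SW}.

\begin{prop}
\label{prop:ext}
Let $\sE$ satisfy {\rm(H1)} and let $A$ be given by Theorem~\ref{thm:JW}. For every non-zero $b\in\cT_A$ there is a non-zero $\kappa\in\Ext^1(\sE,\sE)$ with $\res(\kappa)=\iota(b)$.
\end{prop}

\begin{proof}
The proof has four steps.

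\setcounter{step}{0}
\begin{step}
$b$ is given by a solution $\alpha$ of \eqref{eq:dolbeault} over $V\setminus\sing\sE$ with $|\alpha|=O(r^{-2})$.
\end{step}

Let $\bar b$ be the average of $b$ over $S^1$. Since $\iota(b)$ is independent of $\beta$, the solution $b-\bar b$ decays exponentially. Applying \eqref{eq:pythagoras} to cut-offs of $b-\bar b$ shows that $\del_\beta b=0$. So $b=(\xi,\eta\,\rd\beta+a)$ is a solution of $D_Ab=0$ over $V\setminus\sing\sE$. By Proposition~\ref{prop:regularity}, $|b|=O(r^{-2})$.

The functions $|\xi|$ and $|\eta|$ are subharmonic. They are $o(r^{-4})$ at the singular points, so they extend subharmonically to $V$. They tend to zero along the end, so they vanish. Set $\alpha:=a^{0,1}$.

\begin{step}
With $U:=Z\setminus\sing\sE$, the form $\alpha$ defines a class $[\alpha]\in H^1(U,\sEnd_0(\sE))$ whose restriction to $\Sigma$ is $\iota(b)$.
\end{step}

Along the end, $\alpha$ is the sum of $\iota(b)^{0,1}$ and an exponentially decaying term. With respect to a smooth metric on $Z$, this gives $|\alpha|=O(|w|^{\delta-1})$. A cut-off argument shows that $\delbar\alpha=0$ holds across $\Sigma$ in the sense of currents. Thus
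\[
  \alpha=\alpha'+\delbar s
\]
with $\alpha'$ smooth and $\delbar$--closed on $U$. The distribution $s$ is smooth away from $\Sigma$ by ellipticity.

Since $\sE|_\Sigma$ is simple, $\delbar$ is injective on sections of $\sEnd_0(\sE)$ over the nearby fibres $\Sigma_w$, with elliptic estimates uniform in $w$. Hence $s|_{\Sigma_w}$ is bounded in every $C^k$ norm as $w\to0$. Passing to a subsequential limit shows that $\iota(b)^{0,1}-\alpha'|_\Sigma$ is exact.

\begin{step}
$[\alpha]$ is the restriction to $U$ of some $\kappa\in\Ext^1(\sE,\sE)$.
\end{step}

The class $[\alpha]$ defines an extension $0\to\sE\to\sG\to\sE\to0$ over $U$. Push it forward to $Z$. Because $\sE$ is reflexive, the result is an extension of $\sE$ by $\sE$, provided that every germ $e$ of a section of $\sE$ at a singular point lifts to $\sG$. This is the case if $\alpha e$ has a $\delbar$--primitive with values in $\sE$ over a punctured ball.

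Identify $\sE$ with $\sE_0\subset\sO^3$ and regard $\alpha e$ as a $\C^3$--valued form. By Theorem~\ref{thm:JSW}, the norms on endomorphisms defined by $H$ and by the Euclidean metric are uniformly equivalent. The relation $z\cdot e=0$ forces $e(0)=0$, so $|\alpha e|=O(r^{-1})$ in the Euclidean norm. In particular, $\alpha e$ lies in $L^3$ and is $\delbar$--closed across the origin. On a smaller ball there is therefore a $\C^3$--valued function $\gamma$ with
\begin{equation}
\label{eq:gamma}
  \delbar\gamma=\alpha e\quad\text{and}\quad\gamma\in W^{1,3}\subset L^6.
\end{equation}
The function $z\cdot\gamma$ is holomorphic, since $z\cdot\alpha e=0$. It vanishes at the origin, since $r^{-1}\notin L^6$. So $z\cdot\gamma=z\cdot\gamma'$ for some holomorphic $\gamma'$, and $\gamma-\gamma'$ is the required primitive.

\begin{step}
If $\kappa=0$, then $b=0$.
\end{step}

In this case we can take $\alpha'=0$ in Step 2, so that $\alpha=\delbar s$ and $\iota(b)=0$. Then $\alpha$ decays exponentially along the end. By the estimates on the fibres, so does $s$.

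Near a singular point, let $e$ and $\gamma$ be as in \eqref{eq:gamma}. Then $se-\gamma$ is holomorphic on a punctured ball, and it extends by Hartogs' theorem. So $se\in L^6$. Take for $e$ the three cross products $e_j$ of $z$ with the standard basis vectors. They are homogeneous of degree one and span $\sE_0$ away from the origin. Hence $r|s|\leq c\sum_j|se_j|\in L^6$, and
\[
  \int_{\varrho\leq r\leq2\varrho}\varrho^{-1}|s||\alpha|\leq c\varrho^{-4}\int_{r\leq2\varrho}r|s|=O(\varrho).
\]
We may therefore integrate by parts: $\|\alpha\|_{L^2}^2=\langle\delbar s,\alpha\rangle_{L^2}=\langle s,\delbar^*\alpha\rangle_{L^2}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sequence
\[
  \Ext^1(\sE_\pm,\sE_\pm(-\Sigma_\pm))\to\Ext^1(\sE_\pm,\sE_\pm)\xrightarrow{\res_\pm}H^1_{A_{\infty,\pm}}
\]
is exact, so $\res_\pm$ is injective by (H3). By Proposition~\ref{prop:ext}, $\iota$ is injective on $\cT_{A_\pm}$ and takes values in $\im(\res_\pm)$. Now (H4) implies \eqref{eq:transverse}, and Theorem~\ref{thm:gluing} applies.
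\end{proof}

\section{An example}
\label{sec:example}

We prove Theorem~\ref{thm:example}, using the lattice approach to matching from \cite[Section 6]{CHNP}. The first Chern classes of our sheaves agree on $\Sigma$ only modulo $2$. This suffices because (H2) concerns $\PU(2)$--bundles.

\subsection{The building blocks}

The $K3$ lattice $\Lambda$ contains two orthogonal hyperbolic planes, with standard bases $x_1,y_1$ and $x_2,y_2$. The vectors $e_1:=x_1+y_1$ and $e_2:=y_1+x_2+y_2$ span a primitive positive definite sublattice $M$, with $e_1^2=e_2^2=2$ and $e_1\cdot e_2=1$. Set $h_+:=e_1$ and $h_-:=2e_2-e_1$. Then
\[
  h_+^2=2,\qquad h_-^2=6,\qquad h_+\cdot h_-=0,\qquad h_+\equiv h_-\bmod 2\Lambda .
\]
The orthogonal complement of $M$ has signature $(1,19)$. Choose $k_0\in M^\perp\otimes\R$ with $k_0^2=1$, general enough that $k_0^\perp\cap\Lambda=M$. No non-zero element of $\Lambda$ is orthogonal to all of $h_+$, $h_-$ and $k_0$. By the surjectivity of the period map, there is a marked hyperkähler $K3$ surface $\Sigma$ with
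\[
  ([\omega_I],[\omega_J],[\omega_K])=(h_+/\sqrt2,\ h_-/\sqrt6,\ \pm k_0).
\]
Let $\Sigma_+$ and $\Sigma_-$ be $\Sigma$ with the triples $(\omega_I,\omega_J,\omega_K)$ and $(\omega_J,\omega_I,-\omega_K)$, and let $\fr$ be the identity. Then $\Pic(\Sigma_\pm)=M\cap h_\mp^\perp=\Z h_\pm$, and $h_\pm$ is ample.

By \cite{SD}, $\Sigma_+$ is a double plane branched along a smooth sextic $\{f_6=0\}$. It is therefore the anticanonical divisor $\{X_3=0\}$ in
\[
  W_+:=\{X_4^2=X_3^3+f_6(X_0,X_1,X_2)\}\subset\PP(1,1,1,2,3).
\]
This is a smooth del Pezzo $3$--fold of degree one: with $H:=\sO(1)$, we have $-K_{W_+}=2H$ and $H^3=1$.

Again by \cite{SD}, $\Sigma_-$ is the intersection of a quadric $W_-\subset\PP^4$ with a cubic. The quadric is smooth. Otherwise it would contain a plane, and $\Sigma_-$ would contain a curve of degree $3$, whereas all degrees are divisible by $6$. We write $H:=\sO(1)$ on $W_-$ as well. In both cases $H|_{\Sigma_\pm}=h_\pm$.

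Choose a general curve in the base-point-free linear system $|{-K_{W_\pm}}|_{\Sigma_\pm}|$. It is smooth, and it is the base locus of an anticanonical pencil containing $\Sigma_\pm$. Blowing it up gives a building block $(Z_\pm,\Sigma_\pm)$ \cite[Proposition 3.15]{CHNP}. Every ample class on $Z_\pm$ restricts to a positive multiple of $h_\pm$. So the two building blocks match.

\subsection{The sheaves}

The sections $X_0,X_1,X_2$ form a basis of $H^0(W_+,H)$. They have a single common zero $p=[0:0:0:1:1]$, which is transverse and does not lie on $\Sigma_+$. Define $\sE_+$ over $Z_+$ by pulling back the sequence
\begin{equation}
\label{eq:euler}
  0\to\sO(-H)\xrightarrow{(X_0,X_1,X_2)}\sO^3\to\sE_+\to0 .
\end{equation}
It is locally free away from $p$. Near $p$ it is isomorphic to $\sE_0$, by exactness of the Koszul complex.

Let $\sE_-$ be the pullback of the dual spinor bundle of $W_-$. By \cite{Ott}, this bundle has rank $2$, its first Chern class is $H$, and its second Chern class is that of a line. It has no infinitesimal deformations, $H^0(W_-,\sE_-(-H))=0$, and $H^1(W_-,\sE_-(kH))=0$ for all $k$. Pulling back from $W_\pm$ to $Z_\pm$ does not change the cohomology of vector bundles.

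\begin{proof}[Proof of Theorem~\ref{thm:example}]
We check the four hypotheses.

(H1). We have $c_1(\sE_\pm|_{\Sigma_\pm})=h_\pm$ and $\Pic(\Sigma_\pm)=\Z h_\pm$. So stability is equivalent to $H^0(\Sigma_\pm,\sE_\pm(-H))=0$. For $\sE_+$ this follows from \eqref{eq:euler} and $H^1(\Sigma_+,\sO(-2H))=0$. For $\sE_-$ it follows from $H^0(W_-,\sE_-(-H))=H^1(W_-,\sE_-(-4H))=0$.

(H2). The second Chern numbers of $\sE_+|_{\Sigma_+}$ and $\sE_-|_{\Sigma_-}$ are $2$ and $3$. Thus $4c_2-c_1^2=6$ in both cases. Since $h_-\equiv h_+\bmod2$, the $\PU(2)$--bundle carrying $A_{\infty,-}$ lifts to a $\mathrm U(2)$--bundle with $c_1=h_+$ and $c_2=2$. Lift $A_{\infty,-}$ to a connection whose central curvature is a constant multiple of $\omega_I$. This lift is an irreducible Hermitian--Einstein connection over $\Sigma_+$. It defines a stable bundle $\sE'$ with the Chern classes of $\sE_+|_{\Sigma_+}$.

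We now use Mukai's argument. By Riemann--Roch, $\chi(\sE',\sE_+|_{\Sigma_+})=8-6=2$. By Serre duality there is a non-zero map between the two bundles in one direction or the other, and by stability it is an isomorphism. The uniqueness of the ASD connection on a stable bundle \cite{Don1} yields $\bar\fr$.

(H3) and (H4). We claim that $\Ext^1(\sE_\pm,\sE_\pm)=0$. For $\sE_-$ this was quoted above. For $\sE_+$, \eqref{eq:euler} gives an exact sequence
\[
  H^0(\sE_+)^3\to H^0(\sE_+(H))\to\Ext^1(\sE_+,\sE_+)\to H^1(\sE_+)^3.
\]
By Kodaira vanishing on $W_+$, $H^1(\sO)=H^2(\sO(-H))=0$. Hence $H^1(\sE_+)=0$, and $H^0(\sE_+(H))$ is a quotient of $H^0(H)^3$. Since $X_0,X_1,X_2$ span $H^0(H)$, the first map is onto. This proves the claim, and (H4) follows.

Finally, $\Hom(\sE_\pm,\sE_\pm|_{\Sigma_\pm})=\C$ is spanned by the restriction of the identity. Therefore $\Ext^1(\sE_\pm,\sE_\pm(-\Sigma_\pm))$ injects into $\Ext^1(\sE_\pm,\sE_\pm)=0$, which is (H3).

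So Theorem~\ref{thm:main} applies, with $S=S^1\times\{p\}$.
\end{proof}

\end{document}
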